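\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Near Neighbor Search in Schatten and Uniformly Curved Norms:\\ Approximation Three Is Achievable and Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Average distortion embeddings give near neighbor search (NNS) data structures for many norms, with an approximation factor that deteriorates as the norm moves away from the Euclidean one. For the Schatten-$p$ norm with $p>2$, the data structure of Kush, Nikolov and Tang has approximation on the order of $p$ and exponential pre-processing time.

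We show that, once polynomial space is allowed, the approximation need not depend on the norm. For every fixed $1\le p<\infty$ and $\eps>0$, we give a $(3+\eps)$-approximate data structure for Schatten-$p$ with polynomial pre-processing time and query time logarithmic in the size of the dataset. In the cell-probe model, the same approximation is achievable for every norm that is uniformly curved in the sense of Pisier.

The constant $3$ is optimal. Under the Strong Exponential Time Hypothesis, polynomial pre-processing and query time $n^{1-\delta}$ force approximation $3-O(\frac{\log p}{p})$ in Schatten-$p$. Moreover, no Schatten norm other than the Frobenius norm admits approximation arbitrarily close to $1$. For the nuclear norm at least $\sqrt2$ is necessary, and near $p=2$ the best factor is $1+\Theta(|p-2|)$.
\end{abstract}

\section{Introduction}

In nearest neighbor search we pre-process a set $P$ of $n$ points in a normed space $X$, so that a point of $P$ close to a given query can be found quickly. A solution is measured by its pre-processing time, its space and its query time. In high dimension one settles for approximate answers, and a standard reduction~\cite{IM98} allows us to fix the distance scale.

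\begin{definition}
In the $(c,r)$-NNS problem, a query $q\in X$ is promised to satisfy $\|q-x^*\|\le r$ for some $x^*\in P$. With probability at least $\frac23$, the data structure must return some $x\in P$ with $\|q-x\|\le cr$.
\end{definition}

The achievable factor $c$ depends on the geometry of $X$. In $\ell_1^d$ and $\ell_2^d$, every $c>1$ is possible with polynomial space and query time $\poly(d\log n)$~\cite{IM98,KOR00}. In $\ell_\infty^d$, decision trees of polynomial size achieve no constant factor~\cite{ACP08}.

Between these extremes, the main general tool has been the theory of non-linear spectral gaps and average distortion embeddings~\cite{ANNRW1,ANNRW2,Naor21}. It gives approximation $O(p)$ with nearly linear space for $\ell_p$, and for its matrix analogue, the Schatten-$p$ norm. Kush, Nikolov and Tang~\cite{KNT21} made the pre-processing polynomial for $\ell_p$, and for Schatten-$p$ with $p\le2$. For Schatten-$p$ with $p>2$ their pre-processing remains exponential in the dimension. Later work on $\ell_p$ obtained approximation $O(\log p)$~\cite{AS25}, a fixed constant with polynomial space~\cite{BBMWWZ25}, and faster queries~\cite{KP26}. We know of no published counterpart of the first two results for matrices.

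The question behind this line of work, emphasized in~\cite{KNT21}, is which geometric features of a space govern NNS. We study it for data structures of polynomial size. \emph{Must the approximation deteriorate together with the average distortion? If not, can it be brought arbitrarily close to $1$, as in Euclidean space?} For the Schatten norms, both answers are negative.

\subsection{Our Results on Near Neighbor Search}

The Schatten-$p$ norm $\|x\|_p$ of a matrix is the $\ell_p$ norm of its singular values. We write $p'=p/(p-1)$.

\begin{theorem}\label{thm:schatten}
Let $1\le p<\infty$, $\eps\in(0,1]$ and $r>0$. There is a data structure for the $(3+\eps,r)$-NNS problem over $n$-point sets of $d\times d$ matrices in the Schatten-$p$ norm with
\begin{itemize}
\item pre-processing time and space $n^{K}\poly(d)$;
\item query time $K\log n\cdot\poly(d)$.
\end{itemize}
Here $K=(2/\eps)^{O(\max\{p,p'\})}$ if $p>1$, and $K=(2/\eps)^{O(1/\eps)}$ if $p=1$.
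\end{theorem}

Splitting $P$ into groups of size $n^{\kappa/K}$, for $\kappa\in(0,1)$, gives the same approximation with pre-processing $n^{1+\kappa}\poly(d)$ and query time $n^{1-\kappa/K}\poly(d\log n)$. In particular, $n$ queries can be answered in truly subquadratic time, including the pre-processing.

The factor $3+\eps$ is not special to matrices. For a Banach space $X$, let $\Delta_X(\delta)$ be the supremum of the norms of $T\otimes\mathrm{id}_X:L_2(\nu;X)\to L_2(\mu;X)$. Here $\mu,\nu$ range over finitely supported probability measures, and $T$ ranges over operators that have norm at most $1$ on $L_1$ and on $L_\infty$, and norm at most $\delta$ on $L_2$. Following Pisier~\cite{Pis10}, $X$ is \emph{uniformly curved} if $\Delta_X(\delta)\to0$ as $\delta\to0$. This class contains the commutative and non-commutative $L_p$ spaces for $1<p<\infty$, all complex interpolation spaces between a Banach space and a Hilbert space, and all uniformly convex Banach lattices. It is closed under subspaces, quotients and equivalent renormings.

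\begin{theorem}\label{thm:curved}
Let $X$ be uniformly curved and let $\eps\in(0,1]$. There is a constant $K$, depending only on $\eps$ and $\Delta_X$, such that the $(3+\eps,r)$-NNS problem in every $d$-dimensional subspace of $X$ has a cell-probe data structure with space $n^K\poly(d)$ and $K\log n\cdot\poly(d)$ probes per query.
\end{theorem}

Close to the Frobenius norm we can do better.

\begin{theorem}\label{thm:near2}
Let $\frac43\le p\le4$, $\eps\in(0,1]$ and $c=1+80\,|\frac1p-\frac12|+\eps$. The $(c,r)$-NNS problem in Schatten-$p$ has a data structure with pre-processing time and space $n^{\poly(1/\eps)}\poly(d)$, and query time $\poly(d\log n/\eps)$.
\end{theorem}

\subsection{Our Results on Hardness}

The Orthogonal Vectors Conjecture (OVC) states that for every $\delta>0$ there is a $C$ such that no randomized $O(n^{2-\delta})$-time algorithm decides whether two $n$-element subsets of $\{0,1\}^{C\log n}$ contain an orthogonal pair, one vector from each. It follows from the (randomized) Strong Exponential Time Hypothesis~\cite{Wil05}. Define
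\[
c_p=\max\left\{2^{|1/p-1/2|},\ \sup_{k\in\mathbb N}\frac{3\cdot4^{-k/p}}{1+2^{1-k/2}}\right\}.
\]

\begin{theorem}\label{thm:hard}
Assume OVC. Let $1\le p<\infty$, $1\le c<c_p$ and $\delta>0$. In the Schatten-$p$ norm, even when $d=\poly(\log n)$:
\begin{itemize}
\item no algorithm running in time $n^{2-\delta}\poly(d)$ can distinguish pairs of $n$-point sets at distance at most $r$ from pairs at distance more than $cr$;
\item no $(c,r)$-NNS data structure has pre-processing time $\poly(nd)$ and query time $n^{1-\delta}\poly(d)$.
\end{itemize}
\end{theorem}

The point is that $c_p$ does not depend on $\delta$. Rubinstein's hardness factor for $\ell_p$ with fixed finite $p$ tends to $1$ as $\delta\to0$~\cite{Rub18}, and this is unavoidable for $\ell_1$ and $\ell_2$. To our knowledge, Theorem~\ref{thm:hard} is the first hardness result with a fixed factor for a uniformly convex norm.

Let $c^*(p)$ be the infimum of the factors achievable in Schatten-$p$ with polynomial pre-processing and query time $n^{1-\Omega(1)}\poly(d)$. Take $k=\lceil2\log_2p\rceil$ in the definition of $c_p$ when $p$ is large. Under OVC, our theorems give
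\[
\sqrt2\le c^*(1)\le3,\qquad
c^*(p)=1+\Theta(|p-2|)\ \text{ as }p\to2,\qquad
3-O\Big(\frac{\log p}{p}\Big)\le c^*(p)\le3\ \text{ as }p\to\infty .
\]

These results leave several things unsettled. They do not determine $c^*(p)$ for any fixed $p\ne2$. They do not improve on~\cite{KNT21} when both space $n^{1+\eps}$ and query time $n^\eps$ are required. They also do not cover arbitrary uniformly convex norms.

\subsection{Notation and Assumptions}

We rescale so that $r=1$, and assume $n\ge2$. We write $B_X$ for the closed unit ball of $X$, and $X^*$ for its dual. Replacing a matrix $x$ by $\left(\begin{smallmatrix}0&x\\x^\top&0\end{smallmatrix}\right)$ multiplies all Schatten-$p$ distances by $2^{1/p}$, so we work with real symmetric matrices. The dual of Schatten-$p$ is Schatten-$p'$, under $\ip uy=\tr(uy)$.

For real $s\neq0$ and complex $\zeta$, let $s^{[\zeta]}=\sign(s)|s|^\zeta$, and let $0^{[\zeta]}=0$. For a symmetric matrix $x$, the matrix $x^{[\zeta]}$ is obtained by applying this function to the eigenvalues.

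Input points have $\poly(d)$ bits. We describe the algorithms with exact eigendecompositions and exact solutions of convex programs. The remark at the end of Section~\ref{sec:median} explains why polynomial precision suffices.

\subsection{Techniques}

Our data structure is a decision tree that maintains a probability vector $w$ on $P$. At each node the query answers one question, and $w$ is updated multiplicatively. The weight of the true neighbor grows in expectation until the query finds an acceptable point. Searching by repeatedly querying a weighted median is an idea from noisy binary search in graphs~\cite{EKS16}.

The median takes the place of the centering step in average distortion embeddings. At a weighted median $m$, the norming functionals $u_x$ of the vectors $x-m$ average to zero. If the neighbor $x^*$ is within distance about $1$ of $m$, then the data point closest to $m$ is within distance about $3$ of the query. Otherwise $\ip{u_{x^*}}{q-m}$ is a constant fraction of $\|q-m\|$, whereas the weighted average of $\ip{u_x}{q-m}$ is zero. So it suffices to sketch the \emph{duality pairing}, and we never need to sketch the distance.

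Communication protocols for the duality pairing of symmetric norms were studied in~\cite{ABF23}. Our sketches come from the duality and interpolation arguments that underlie Pisier's theory~\cite{Pis10}. The nuclear norm is not uniformly curved. For it we prove a trace inequality, in the spirit of the quantum Chernoff bound~\cite{Aud07}, which transfers the test to a nearby Schatten norm.

For the lower bound, we use the distributed PCP framework~\cite{ARW17,Rub18} with a matrix gadget. Two reflections are at different Schatten-$p$ distances according to whether they commute or anticommute, and Pauli matrices realize any pattern of commutation. The gap of the gadget is therefore independent of the alphabet size of the PCP. Anticommuting matrices have been used in other hardness results, e.g.~\cite{BRS17}. The values that produce the ratio $3$ are modelled on Indyk's reduction from partial match to $\ell_\infty$~\cite{Ind01}.

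\section{Search Trees from Reweighting}

We first isolate what has to be supplied at a single node of the tree. Throughout, $w$ is a probability vector on $P$ with positive entries.

\begin{definition}\label{def:round}
Let $\gamma\in(0,1]$. A \emph{$(c,\gamma)$-round} for $w$ consists of a point $z\in P$, a random map $a:X\to A$ with $|A|\le4$, and random \emph{payoffs} $s_i:P\to[-2,2]$ for $i\in A$, such that:
\begin{enumerate}
\item with probability $1$, $\sum_xw(x)s_i(x)\le0$ for every $i\in A$;
\item if $x\in P$, $\|q-x\|\le1$ and $\|q-z\|>c$, then $\E[s_{a(q)}(x)]\ge\gamma$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lm:tree}
Suppose that every $w$ has a $(c,\gamma)$-round. Then the $(c,1)$-NNS problem on $P$ is solved by a random decision tree of depth $O(\gamma^{-2}\log n)$ with $n^{O(1/\gamma^2)}$ nodes. Each node stores the point $z$ and the map $a$ of one round.
\end{lemma}

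\begin{proof}
The root has the uniform weights. At a node with weights $w$, we sample a round using fresh randomness. For each $i\in A$ we create a child with weights
\[
w_i(x)=\frac{w(x)\big(1+\frac\gamma8s_i(x)\big)}{\sum_{x'}w(x')\big(1+\frac\gamma8s_i(x')\big)}.
\]
We continue to depth $T=\lceil48\gamma^{-2}\ln n\rceil$. At a node of depth less than $T$, a query $q$ returns $z$ if $\|q-z\|\le c$, and otherwise moves to the child $a(q)$. It fails if it reaches depth $T$.

Fix $q$ and $x^*\in P$ with $\|q-x^*\|\le1$. By the first property of a round, the denominator above is at most $1$. Condition on the query reaching a given node and not stopping there. This event does not depend on the randomness of that node. Since $\ln(1+v)\ge v-v^2$ for $|v|\le\frac14$, the second property gives
\[
\E\big[\ln w_{a(q)}(x^*)-\ln w(x^*)\big]\ge\frac\gamma8\cdot\gamma-\frac{\gamma^2}{64}\cdot4=\frac{\gamma^2}{16}.
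\]
The quantity $\ln w(x^*)$ starts at $-\ln n$ and is never positive. Hence the expected number of moves is at most $16\gamma^{-2}\ln n$. By Markov's inequality, the query makes $T$ moves with probability at most $\frac13$.
\end{proof}

\section{From Pairing Sketches to Data Structures}\label{sec:median}

\begin{definition}
An \emph{$(\eta,\beta)$-pairing sketch} for $X$ is a random pair of maps $s:B_{X^*}\to\{\pm1\}$ and $b:B_X\to\{\pm1\}$ such that
\[
\big|\E[s(u)b(y)]-\beta\ip uy\big|\le\beta\eta\qquad\text{for all }u\in B_{X^*},\ y\in B_X .
\]
It is \emph{efficient} if it can be sampled, stored and evaluated in time polynomial in the dimension.
\end{definition}

We use such sketches in the following way. Suppose that $u_x\in B_{X^*}$ and $\sum_xv(x)u_x=0$ for a probability vector $v$. Put $\bar s=\sum_xv(x)s(u_x)$. Applying the definition to each $u_x$, we get
\begin{equation}\label{eq:center}
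\E\big[b(y)\big(s(u_x)-\bar s\big)\big]\ge\beta\big(\ip{u_x}y-2\eta\big)\qquad\text{for all }y\in B_X.
\end{equation}

\begin{lemma}\label{lm:median}
Let $X$ be finite dimensional and let $\eps\in(0,1]$. If $X$ has an $(\eps/20,\beta)$-pairing sketch, then every $w$ has a $(3+\eps,\beta\eps/10)$-round.
\end{lemma}

\begin{proof}
Let $m\in X$ minimize $\sum_xw(x)\|x-m\|$. Zero is a subgradient of this function at $m$, so there are $u_x\in B_{X^*}$ with
\[
\ip{u_x}{x-m}=\|x-m\|\quad\text{for all }x\in P,\qquad\sum_xw(x)u_x=0 .
\]
Let $z$ be a point of $P$ closest to $m$. Given $q$, let $y=(q-m)/\|q-m\|$, with $y=0$ if $q=m$. Define
\[
a(q)=b(y),\qquad s_i(x)=i\cdot\big(s(u_x)-\bar s\big)\quad\text{for }i\in\{\pm1\},
\]
where $\bar s=\sum_xw(x)s(u_x)$. The payoffs lie in $[-2,2]$ and have $w$-average zero.

Suppose that $\|q-x\|\le1$ and $\|q-z\|>3+\eps$, and put $\rho=\|x-m\|$. Since $\|z-m\|\le\rho$, we have $\|q-z\|\le1+2\rho$, and so $\rho>1+\eps/2$. Moreover, $\ip{u_x}{q-m}\ge\rho-1$ and $\|q-m\|\le\rho+1$. Therefore
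\[
\ip{u_x}y\ge\frac{\rho-1}{\rho+1}\ge\frac{\eps}{4+\eps}\ge\frac\eps5 .
\]
By~\eqref{eq:center}, the expected payoff is at least $\beta\eps/10$.
\end{proof}

\paragraph{Precision.} The point $m$ and the functionals $u_x$ solve a pair of dual convex programs. The dual program maximizes $\sum_xw(x)\ip{u_x}x$ subject to $u_x\in B_{X^*}$ and $\sum_xw(x)u_x=0$. For Schatten norms, both can be solved to additive error $\xi$ in time polynomial in the input size and $\log(1/\xi)$~\cite{GLS88}. A duality gap of $\xi$ implies $\ip{u_x}{x-m}\ge\|x-m\|-\xi/w(x)$ for every $x$. All weights in the tree are at least $\frac1n(\frac34)^T$, and the estimates above tolerate additive errors that are a small multiple of $\eps$. So polynomially many bits suffice, and $m$ can then be rounded for storage.

\section{Pairing Sketches and Their Applications}

\subsection{Uniformly Curved Spaces}

We use Grothendieck's theorem in its factorization form (see~\cite{Pis12}). If a real matrix $T$ satisfies $s^\top Tb\le\beta$ for all sign vectors $s,b$, then there are probability vectors $\mu_1,\nu_1$ such that
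\begin{equation}\label{eq:gt}
|\xi^\top T\zeta|\le2\beta\,\|\xi\|_{L_2(\mu_1)}\|\zeta\|_{L_2(\nu_1)}\qquad\text{for all }\xi,\zeta .
\end{equation}

\begin{lemma}\label{lm:curved}
Let $X$ be $d$-dimensional, let $\e\in(0,1)$ be denoted by $\eta$, and suppose that $\beta\in(0,1)$ satisfies $\Delta_X(2\beta)\le\eta/8$. Then $X$ has an $(\eta,\beta)$-pairing sketch that is uniform on a list of $O(d\log(2/\eta)/(\beta\eta)^2)$ pairs $(s,b)$.
\end{lemma}

\begin{proof}
Let $\{u_i\}\subseteq B_{X^*}$ and $\{y_j\}\subseteq B_X$ be $\frac\eta4$-nets of size at most $(12/\eta)^d$, and let $G_{ij}=\ip{u_i}{y_j}$. We claim that some convex combination of the matrices $\beta^{-1}sb^\top$, for sign vectors $s,b$, is within $\eta/4$ of $G$ in every entry.

If not, the separation theorem gives a matrix $T$ with $\sum_{i,j}|T_{ij}|=1$ and
\begin{equation}\label{eq:sep}
\sum_{i,j}T_{ij}G_{ij}>\frac\eta4+\beta^{-1}\max_{s,b}s^\top Tb .
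\end{equation}
The left-hand side is at most $1$, so~\eqref{eq:gt} holds for some $\mu_1,\nu_1$. Let $\mu_2$ and $\nu_2$ be the row and column sums of $(|T_{ij}|)$. Put $\mu=(\mu_1+\mu_2)/2$ and $\nu=(\nu_1+\nu_2)/2$, and discard indices of measure zero, on which $T$ vanishes. Define
\[
(\widetilde T\zeta)_i=\frac1{2\mu(i)}\sum_jT_{ij}\zeta_j .
\]
Since $\mu_2\le2\mu$ and $\nu_2\le2\nu$, this operator is a contraction from $L_\infty(\nu)$ to $L_\infty(\mu)$, and from $L_1(\nu)$ to $L_1(\mu)$. Since $\mu_1\le2\mu$ and $\nu_1\le2\nu$, inequality~\eqref{eq:gt} bounds its norm on $L_2$ by $2\beta$. Consequently,
\[
\sum_{i,j}T_{ij}G_{ij}=2\sum_i\mu(i)\,\ip{u_i}{(\widetilde Ty)_i}\le2\Delta_X(2\beta)\le\frac\eta4,
\]
contradicting~\eqref{eq:sep}. This proves the claim.

Now sample the stated number of pairs $(s,b)$ from the convex combination. By Hoeffding's inequality and a union bound, some such sample changes each entry by at most $\eta/4$. Finally, extend $s$ and $b$ to the unit balls by rounding to the nets. This adds an error of at most $\eta/2$.
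\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curved}]
Passing to a subspace does not increase $\Delta_X$. So Lemma~\ref{lm:curved} applies with $\eta=\eps/20$ and a value of $\beta$ independent of $d$. Combine it with Lemmas~\ref{lm:median} and~\ref{lm:tree}. The list of pairs depends only on the norm, so a node stores just $z$, $m$ and an index into the list.
\end{proof}

\subsection{Schatten-$p$ for $1<p<\infty$}

Complex interpolation gives sketches that are also efficient.

\begin{lemma}\label{lm:sketch}
For $1<p<\infty$ and $\eta\in(0,1]$, the Schatten-$p$ norm has an efficient $(\eta,\beta)$-pairing sketch with $\beta\ge(\eta/2)^{\max\{p,p'\}}$.
\end{lemma}

\begin{proof}
Suppose first that $p\ne2$. Let $p_0=\infty$ if $p>2$, and $p_0=1$ if $p<2$. Put $\lambda=2/\max\{p,p'\}$ and $h(\zeta)=(1-\zeta)/p_0+\zeta/2$, so that $h(\lambda)=1/p$. For $\|y\|_p\le1$ and $\|u\|_{p'}\le1$, define
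\[
f(\zeta)=y^{[p\,h(\zeta)]},\qquad g(\zeta)=u^{[p'(1-h(\zeta))]},\qquad F(\zeta)=\tr\big(g(\zeta)f(\zeta)\big).
\]
The function $F$ is analytic and bounded on the strip $0\le\operatorname{Re}\zeta\le1$, and $F(\lambda)=\ip uy$. On the line $\operatorname{Re}\zeta=0$, H\"older's inequality gives $|F|\le1$. On the line $\operatorname{Re}\zeta=1$, both $f$ and $g$ have Frobenius norm at most $1$. If $p=2$, the same properties hold with $f\equiv y$, $g\equiv u$ and $\lambda=3/4$.

The harmonic measure of the strip at $\lambda$ gives mass $1-\lambda$ to the left boundary line and mass $\lambda$ to the right one. On the right line, it is proportional to an explicit probability distribution of points $1+it$~\cite{BL76}. Let $\eta_0=\eta/2$ and $M=\lambda^{-1}\ln(1/\eta_0)$. Apply the Poisson formula to $F(\zeta)e^{M(\zeta-\lambda)}$. The left line contributes at most $e^{-M\lambda}=\eta_0$, so
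\begin{equation}\label{eq:poisson}
\big|\ip uy-\Lambda\,\E_t[v(t)]\big|\le\eta_0,\qquad\text{where }v(t)=\operatorname{Re}\big(e^{iMt}F(1+it)\big),\quad\Lambda=\lambda\eta_0^{1-1/\lambda}.
\end{equation}

Separating real and imaginary parts, we can write $v(t)=\ip{\phi_0}{\psi_0}$ for real vectors of Euclidean length at most $1$. Here $\phi_0$ depends only on $(u,t)$, and $\psi_0$ only on $(y,t)$. Let $\sigma=\eta_0^{1/(2\lambda)}$, and form the unit vectors
\[
\phi=\big(\sigma\phi_0,\sqrt{1-\sigma^2|\phi_0|^2},0\big),\qquad\psi=\big(\psi_0,0,\sqrt{1-|\psi_0|^2}\big).
\]
To sample the sketch, we draw $t$ and a standard Gaussian vector $\Gamma$. We set $s(u)=\sign\ip\Gamma\phi$ and $b(y)=\sign\ip\Gamma\psi$. Then
\[
\E[s(u)b(y)]=\frac2\pi\,\E_t\arcsin\big(\sigma v(t)\big).
\]
We have $|\arcsin v-v|\le|v|^3$ on $[-1,1]$, and $\Lambda\sigma^2\le\eta_0$. Together with~\eqref{eq:poisson}, this shows that the sketch has error at most $2\eta_0\beta$ for $\beta=2\sigma/(\pi\Lambda)$. Finally, $\beta\ge\eta_0^{3/(2\lambda)}\ge\eta_0^{\max\{p,p'\}}$.
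\end{proof}

Theorem~\ref{thm:schatten} for $p>1$ now follows from Lemmas~\ref{lm:tree}, \ref{lm:median} and~\ref{lm:sketch}.

Near $p=2$, we refine the answer using the non-commutative Mazur map $x\mapsto x^{[p/2]}$.

\begin{lemma}\label{lm:mazur}
If $\frac43\le p\le4$ and $\|x\|_p,\|y\|_p\le1$, then
\[
\Big|\,\|x-y\|_p-\big\|x^{[p/2]}-y^{[p/2]}\big\|_2\Big|\le8\,\Big|\frac1p-\frac12\Big| .
\]
\end{lemma}

\begin{proof}
Let $H(\zeta)=x^{[p\zeta]}-y^{[p\zeta]}$, and take any $\zeta_0,\zeta_1\in[\frac14,\frac34]$. Choose $u$ of unit Schatten-$\frac1{1-\zeta_0}$ norm with $\tr(uH(\zeta_0))=\|H(\zeta_0)\|_{1/\zeta_0}$. Put
\[
F(\zeta)=\tr\big(u^{[(1-\zeta)/(1-\zeta_0)]}H(\zeta)\big).
\]
By H\"older's inequality, $|F(\zeta)|\le\|H(\zeta)\|_{1/\operatorname{Re}\zeta}\le2$ whenever $0<\operatorname{Re}\zeta<1$. Cauchy's estimate then gives $|F'|\le8$ on $[\frac14,\frac34]$. Hence
\[
\|H(\zeta_1)\|_{1/\zeta_1}\ge|F(\zeta_1)|\ge\|H(\zeta_0)\|_{1/\zeta_0}-8|\zeta_0-\zeta_1| .
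\]
Apply this to $\frac1p$ and $\frac12$, in both orders.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near2}]
We build the data structure of Theorem~\ref{thm:schatten} with approximation $4$. For each $z\in P$, let $\Phi_z(x)=5\,((x-z)/5)^{[p/2]}$. By Lemma~\ref{lm:mazur}, on the ball of radius $5$ around $z$, the map $\Phi_z$ turns Schatten-$p$ distances into Euclidean ones with additive error at most $\tau=40|\frac1p-\frac12|\le10$. We store the images of the data points in this ball in a Euclidean $(1+\eps/11,1+\tau)$-NNS data structure~\cite{IM98,KOR00}.

A query $q$ first finds some $z$ with $\|q-z\|_p\le4$. Then both $q$ and $x^*$ lie in the ball around $z$. Querying $\Phi_z(q)$ returns a data point at distance at most $(1+\eps/11)(1+\tau)+\tau\le1+2\tau+\eps$ from $q$. A constant number of repetitions restores the success probability.
\end{proof}

\subsection{The Nuclear Norm}

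When $p=1$ we replace the duality pairing by $\tr(x^{[\theta]}y^{[1-\theta]})$, for small $\theta>0$. This is a pairing between Schatten-$\frac1\theta$ and Schatten-$\frac1{1-\theta}$, so Lemma~\ref{lm:sketch} applies to it. The next lemma shows that it is still large for close pairs.

\begin{lemma}\label{lm:trace}
For symmetric matrices $x,y$ and $0<\theta\le\frac14$,
\[
\tr\big(x^{[\theta]}y^{[1-\theta]}\big)\ge(1-4\theta)\|x\|_1-(1+2\theta)\|x-y\|_1 .
\]
\end{lemma}

\begin{proof}
Put $\alpha=1-\theta$. Let $E_r$ and $F_r$ be the spectral projections of $x$ and $y$ for the interval $(-r,r)$, and let
\[
J=\int_0^\infty\theta r^{-1-\theta}\,\tr\big(x^{[\theta]}E_r(x-y)F_r\big)\,dr .
\]
We bound $J$ from above and from below.

Write $\sigma_k$ for the $k$-th largest singular value. The matrices $E_rx$ and $yF_r$ have operator norm at most $r$. Therefore
\[
\sigma_k\big(E_r(x-y)F_r\big)\le\min\{\sigma_k(x-y),2r\}.
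\]
Also, $\int_0^\infty\theta r^{-1-\theta}\min\{\sigma,2r\}\,dr=2^\theta\sigma^\alpha/\alpha$. Von Neumann's trace inequality, followed by the weighted AM--GM inequality, gives
\begin{equation}\label{eq:upper}
J\le\frac{2^\theta}\alpha\sum_k\sigma_k(x)^\theta\sigma_k(x-y)^\alpha\le2\theta\|x\|_1+(1+\theta)\|x-y\|_1 .
\end{equation}

For the lower bound, take orthonormal eigenbases $e_i$ of $x$ and $f_j$ of $y$, with eigenvalues $s_i$ and $t_j$. The matrix $\pi_{ij}=\ip{e_i}{f_j}^2$ is doubly stochastic, and $\ip{e_i}{(x-y)f_j}=(s_i-t_j)\ip{e_i}{f_j}$. Integrating over $r$, we find
\[
J+\tr\big(x^{[\theta]}y^{[\alpha]}\big)=\sum_{i,j}\pi_{ij}\,k(s_i,t_j),\qquad
k(s,t)=\frac{s^{[\theta]}(s-t)}{\max\{|s|,|t|\}^\theta}+s^{[\theta]}t^{[\alpha]},
\]
with $k(0,t)=0$. We claim that $k(s,t)\ge|s|-\theta(|s|+|t|)$. We may assume that $s\neq0$.
\begin{itemize}
\item If $|t|\le|s|$, then $k(s,t)=|s|+\sign(st)\big(|s|^\theta|t|^\alpha-|t|\big)$, and $0\le|s|^\theta|t|^\alpha-|t|\le\theta|s|$.
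\item If $|t|>|s|$, then $k(s,t)=|s|\,|s/t|^\theta\ge|s|\big(1-\theta\ln|t/s|\big)\ge|s|-\theta|t|$.
\end{itemize}
Summing the claim against $\pi$, and using $\|y\|_1\le\|x\|_1+\|x-y\|_1$, we obtain
\[
J+\tr\big(x^{[\theta]}y^{[\alpha]}\big)\ge(1-2\theta)\|x\|_1-\theta\|x-y\|_1 .
\]
Subtracting~\eqref{eq:upper} completes the proof.
\end{proof}

The functionals $(x-m)^{[\theta]}$ do not all have the same norm. To compensate, the next round first uses distances to fixed points to locate the relevant scale.

\begin{lemma}\label{lm:nuclear}
Let $\eps\in(0,1]$. In the nuclear norm, every $w$ has an efficiently computable $(3+\eps,\gamma)$-round with $\gamma=(\eps/2)^{O(1/\eps)}$.
\end{lemma}

\begin{proof}
Unlabelled norms and balls refer to the nuclear norm. Put $\theta=\eps/36$. Let $R$ be the least radius of a closed ball that is centered at a point of $P$ and has weight at least $\frac12$, and let $x_0$ be its center. Every open ball of radius $R/2$, with any center, has weight less than $\frac12$. Otherwise, one of the data points in it would be the center of a closed ball of weight at least $\frac12$ and radius less than $R$.

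Let $Q=\{x\in P:\|x-x_0\|\le R+2\}$, and let $v$ be $w$ conditioned on $Q$. Let $m$ minimize the convex function $\sum_{x\in Q}v(x)\|x-m\|_{1+\theta}^{1+\theta}$. As in the centering argument of~\cite{KNT21}, its gradient vanishes at $m$, which means that
\begin{equation}\label{eq:zero}
\sum_{x\in Q}v(x)\,(x-m)^{[\theta]}=0 .
\end{equation}
Pair~\eqref{eq:zero} with $(x_0-m)^{[1-\theta]}$ and apply Lemma~\ref{lm:trace}. This shows that some $x\in Q$ satisfies
\[
\|x-m\|\le\frac{1+2\theta}{1-4\theta}\|x-x_0\|\le2(R+2).
\]
Hence the whole ball of radius $R+2$ around $x_0$ is within distance $L=4(R+2)$ of $m$.

Let $z$ be a point of $P$ closest to $m$. The answer $a(q)$ and its payoff are defined in three cases. In each of them, $x$ denotes a data point with $\|q-x\|\le1$.

\emph{Case 1: $\|q-x_0\|>R+1$.} The answer is ``out''. Its payoff is $-1$ on the closed ball of radius $R$ around $x_0$, and $+1$ elsewhere. The average payoff is at most $0$, and $x$ receives $+1$.

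\emph{Case 2: Case 1 does not hold, and $\|q-m\|<R/2-1$.} The answer is ``in''. Its payoff is $+1$ on the open ball of radius $R/2$ around $m$, and $-1$ elsewhere. Again the average is at most $0$, and $x$ receives $+1$.

\emph{Case 3: neither case holds.} Now $x\in Q$ and $\|q-m\|\le L$. Let $(s,b)$ be the sketch of Lemma~\ref{lm:sketch} for Schatten-$\frac1{1-\theta}$, with $\eta=\eps/768$. The matrices
\[
y=\big((q-m)/L\big)^{[1-\theta]},\qquad u_{x'}=\big((x'-m)/L\big)^{[\theta]}\quad(x'\in Q)
\]
lie in the unit balls of this space and of its dual, respectively. The answer is $b(y)$. The payoff for the answer $i\in\{\pm1\}$ is $i\cdot(s(u_{x'})-\bar s)$ for $x'\in Q$, and $0$ outside $Q$, where $\bar s=\sum_{x'\in Q}v(x')s(u_{x'})$. Its average is zero.

Suppose that $\|q-z\|>3+\eps$, and put $\rho=\|x-m\|$. As in Lemma~\ref{lm:median}, $\rho>1+\eps/2$. Since Case 2 does not hold, $\rho\ge R/2-2$, and so $L\le8\rho+24\le32\rho$. By Lemma~\ref{lm:trace},
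\[
\ip{u_x}y\ge\frac{(1-4\theta)\rho-(1+2\theta)}L\ge\frac\rho L\Big(\frac\eps{2+\eps}-6\theta\Big)\ge\frac\eps{192}.
\]
By~\eqref{eq:zero} and~\eqref{eq:center}, the expected payoff is at least $\beta\eps/384$, where $\beta\ge(\eta/2)^{1/\theta}$.

There are four possible answers in all. An approximate minimizer $m$ suffices, because the map $x\mapsto x^{[\theta]}$ is H\"older continuous~\cite{Ric15}, and an error of a small multiple of $\eps L^\theta$ in~\eqref{eq:zero} only changes the constants.
\end{proof}

Theorem~\ref{thm:schatten} for $p=1$ follows from Lemmas~\ref{lm:tree} and~\ref{lm:nuclear}.

\section{Hardness of Approximation}

For an $N\times N$ matrix $x$, let $|x|_p=N^{-1/p}\|x\|_p$. If $x$ is block diagonal with blocks of equal size, then $|x|_p^p$ is the average of the same quantity over the blocks. Our gadget encodes membership in a set, with a gap independent of the size of the universe.

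\begin{lemma}\label{lm:gadget}
For all $1\le p<\infty$ and $c<c_p$ there are $r_0>0$ and $r_1>cr_0$ with the following property. For every finite set $\Sigma$, there are symmetric matrices $U_S$ for $S\subseteq\Sigma$, and $V_b$ for $b\in\Sigma$, all of the same size, such that
\[
b\in S\implies|U_S-V_b|_p\le r_0,\qquad b\notin S\implies|U_S-V_b|_p\ge r_1 .
\]
\end{lemma}

\begin{proof}
Take a tensor product of copies of $\R^2$ indexed by $\Sigma\cup\{*\}$. Let $\mathsf X_j$ and $\mathsf Z_j$ act on the $j$-th factor as $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Define
\[
A=A_S=\mathsf Z_*\prod_{j\in S}\mathsf X_j,\qquad B=B_b=\mathsf Z_b .
\]
These matrices are symmetric and square to $I$, and $A$, $B$ and $AB$ have trace zero. If $b\in S$, then $AB=-BA$. If $b\notin S$, then $A$ and $B$ commute, and their four joint eigenspaces have equal dimension.

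\emph{The first gadget.} In the anticommuting case $(A-B)^2=2I$, so $|A-B|_p=\sqrt2$. In the commuting case, half of the singular values of $A-B$ equal $2$ and the rest vanish, so $|A-B|_p=2^{1-1/p}$. Take $V_b=B_b$. Take $U_S=A_S$ if $p\ge2$, and $U_S=A_{\Sigma\setminus S}$ if $p<2$. This achieves $r_1/r_0=2^{|1/p-1/2|}$.

\emph{The second gadget.} For $k\in\mathbb N$, let $e=(I+A)/2$, $f=(I+B)/2$, $E=e^{\otimes k}$ and $F=f^{\otimes k}$. Take $U_S=2E$ and $V_b=I-2F$, so that
\[
U_S-V_b=2(E+F)-I .
\]
If $b\in S$, then $eBe=0$, so $efe=e/2$ and $\|EF\|_\infty=2^{-k/2}$. The matrix $E+F$ is positive semi-definite, and it has the same operator norm as $\left(\begin{smallmatrix}E&EF\\FE&F\end{smallmatrix}\right)$, which is at most $1+\|EF\|_\infty$. So all eigenvalues of $U_S-V_b$ lie in $[-1,1+2^{1-k/2}]$, and we can take $r_0=1+2^{1-k/2}$.

If $b\notin S$, then $EF$ is a projection whose range has a $4^{-k}$ fraction of the dimension. On that range $U_S-V_b=3I$, so we can take $r_1=3\cdot4^{-k/p}$.
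\end{proof}

We combine the gadget with the following protocol.

\begin{lemma}[{\cite[Theorem 3.1]{Rub18}}]\label{lm:ma}
For every $T\in[2,m]$, set disjointness on a universe of size $m$ has a computationally efficient protocol of the following form. Merlin sends Alice $O(\frac{m\log T}T)$ bits. Alice and Bob then toss $O(\log m)$ shared coins, Bob sends Alice $O(T\log T)$ bits, and Alice accepts or rejects. If the sets are disjoint, some message of Merlin makes Alice always accept. Otherwise, for every message of Merlin, she accepts with probability at most $\frac12$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $r_0,r_1$ from Lemma~\ref{lm:gadget}, and a constant $j$ with $(1-2^{-j})^{1/p}r_1>cr_0$. Consider an instance of Orthogonal Vectors in dimension $m=C\log n$, for an arbitrary constant $C$.

Choose the constant $T$ in Lemma~\ref{lm:ma} so that Merlin has at most $n^{\delta/2}$ possible messages. Repeat the remainder of the protocol $j$ times, with Alice accepting only if all repetitions accept. Bob's combined message comes from a set $\Sigma$ of constant size, and the set $\Omega$ of coin sequences has size $\poly(\log n)$.

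Fix a message $\mu$ of Merlin. For a vector $x$ of the first set and $\omega\in\Omega$, let $S(x,\omega)\subseteq\Sigma$ be the set of Bob's messages that Alice accepts. For a vector $y$ of the second set, let $b(y,\omega)$ be the message Bob sends. Map these vectors to the block diagonal matrices
\[
\widehat x=\bigoplus_{\omega\in\Omega}U_{S(x,\omega)},\qquad\widehat y=\bigoplus_{\omega\in\Omega}V_{b(y,\omega)},
\]
which have size $d=\poly(\log n)$.

If $x$ and $y$ are orthogonal, then for some $\mu$ every block is accepting, and $|\widehat x-\widehat y|_p\le r_0$. If they are not, then for every $\mu$ at least a $1-2^{-j}$ fraction of the blocks is rejecting, and
\[
|\widehat x-\widehat y|_p\ge(1-2^{-j})^{1/p}r_1>cr_0 .
\]
Suppose that the algorithm in the first part of the theorem exists. Running it $O(\log n)$ times for each $\mu$ solves Orthogonal Vectors in time $n^{2-\delta/2}\poly(\log n)$, for every $C$. This contradicts OVC.

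For the second part, suppose that a data structure has pre-processing time $n^K\poly(d)$ with $K\ge1$, and query time $n^{1-\delta}\poly(d)$ with $\delta\le1$. Split one of the two sets into groups of size $n^{1/(2K)}$, and build the data structure for each group. Query each group with every point of the other set, and check the distances of the returned points. The total time is $(n^{3/2}+n^{2-\delta/(2K)})\poly(d)$, contradicting the first part.
\end{proof}

\section{Conclusion and Open Problems}

With polynomial space, approximation $3+\eps$ is possible in every Schatten-$p$ norm with $p<\infty$, and, in the cell-probe model, in every uniformly curved norm. The geometry affects only the exponent of the space bound. Under OVC, no smaller constant works for all Schatten norms with polynomial pre-processing, and each one other than the Frobenius norm has a threshold strictly above $1$.

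For $p\ne2$ our upper and lower bounds on this threshold do not meet. The nuclear norm is a natural first case.

\begin{problem}
Determine $c^*(1)$. Is it equal to $\sqrt2$?
\end{problem}

Uniform curvature enters our argument only through the pairing sketch. The nuclear norm shows that it is not necessary for the conclusion.

\begin{problem}
Does every uniformly convex norm admit NNS with constant approximation, polynomial space and query time $\poly(d\log n)$, at least in the cell-probe model? If so, can the constant be chosen independently of the norm?
\end{problem}

\end{document}
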